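\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,mathtools,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\dO}{{\partial\Omega}}
\newcommand{\Hh}{\mathsf H}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\title{Long time propagation of chaos and Gaussian fluctuations\\ for the 2D vortex model with a no-slip wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Brownian point vortices in a planar domain. They interact through the exact Biot--Savart kernel, and the wall emits new vortices wherever the fluid slips. At any Reynolds number, we prove that $O(N)$ vortices follow the no-slip Navier--Stokes flow with the nearly optimal accuracy $N^{-1/2+\varepsilon}$, uniformly up to time $\exp(N^c)$. We then identify the fluctuations at the exact scale $N^{-1/2}$. They are Gaussian, and they solve the linearised Navier--Stokes equations with a white noise force and, again, the no-slip condition.
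\end{abstract}

\section{Introduction}

\subsection{Framework}

Let $\Omega\subset\mathbb R^2$ be a smooth, bounded, simply connected domain with outer normal $n$. We want to describe, by a system of particles, the solution of
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \nabla\cdot u=0,\qquad u|_{\dO}=0 .
\end{equation}
Let $G$ be the Dirichlet Green function of $-\Delta$. Let $K(x,y)=-\nabla_x^\perp G(x,y)$ be the Biot--Savart kernel and $P(y,\sigma)=K(\sigma,y)\cdot n^\perp(\sigma)$ the Poisson kernel. For a measure $m$ we set
\[
Km(x)=\int K(x,y)\,m(dy),\qquad Bm(\sigma)=\int P(y,\sigma)\,m(dy).
\]
Thus $Km$ is the velocity field with vorticity $m$, and $Bm$ is its slip along the wall. The vorticity $\omega=\operatorname{curl}u$ satisfies
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega=\Delta\omega,\qquad u=K\omega,\qquad B\omega=0 .
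\end{equation}
The first two relations form the usual McKean--Vlasov equation of the vortex model. The third is a nonlocal constraint, which the wall maintains by producing vorticity \cite{Lig63}. Chorin \cite{Cho73,Cho78} proposed to mimic this by creating vortices that cancel the slip.

We consider a continuous time form of his idea, with parameters $N$ and $\kappa$. The state at time $t$ is a finite family of positions $X^i_t\in\overline\Omega$ and signs $\mathsf s_i=\pm1$, indexed by $i\in I_t$. We write
\[
\omega^N_t=\frac1N\sum_{i\in I_t}\mathsf s_i\delta_{X^i_t},\qquad
\mu^N_t=\frac1N\sum_{i\in I_t}\delta_{X^i_t},\qquad
u^N_t=K\omega^N_t,\qquad \gamma^N_t=B\omega^N_t .
\]
The dynamics has three rules.
\begin{itemize}
\item \emph{Motion.} With independent Brownian motions $W^i$ and boundary local times $\ell^i$,
\begin{equation}\label{SDE}
dX^i_t=b^i_t\,dt+\sqrt2\,dW^i_t-n(X^i_t)\,d\ell^i_t,\qquad
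b^i_t=\frac1N\sum_{j\in I_t\setminus\{i\}}\mathsf s_jK(X^i_t,X^j_t).
\end{equation}
\item \emph{Emission.} The wall element $d\sigma$ emits a vortex of sign $-\operatorname{sgn}\gamma^N_t(\sigma)$ at rate $\kappa N|\gamma^N_t(\sigma)|\,d\sigma$.
\item \emph{Absorption.} Vortex $i$ is removed when $\ell^i$ reaches an independent standard exponential variable.
\end{itemize}
The emitted flux $-\kappa\gamma^N$ is the boundary condition used in vortex computations \cite{KLP94}, where $1/\kappa$ is the time step. Absorption keeps the number of vortices bounded and does not affect the limit velocity. Nothing is regularised, and the dynamics does not use the solution of \eqref{NS}.

Without a wall, the vortex model is well understood. Convergence with a cutoff was proved in \cite{MP82,Lon88}, and without cutoff in \cite{Osa86,FHM14}. Jabin and Wang \cite{JW18} obtained the rate $N^{-1/2}$ on the torus, and Guillin, Le Bris and Monmarch\'e \cite{GLBM} made it uniform in time. The whole plane is treated in \cite{FW23}, sharp rates for marginals in \cite{Wan24}, and Gaussian fluctuations in \cite{WZZ23}.

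Much less has been published in the presence of a wall, and \cite{FHM14} singles this case out as much more difficult. Benfatto and Pulvirenti \cite{BP86} justified Chorin's splitting in the half-plane, at the level of the equation and without particles. Benachour, Roynette and Vallois \cite{BRV01} represented a given solution by a nonlinear branching process. The closest works are those of Jourdain and M\'el\'eard \cite{JM04} and of Grotto, Luongo and Maurelli \cite{GLM23}. They prove convergence of reflected particles with births on the boundary, but the kernel is regularised and the flux of vorticity is \emph{prescribed}. For no-slip flows this flux is an unknown, which the particles must produce themselves. Here we close this feedback loop, with the exact kernel, and obtain the three refinements known on the torus: a rate with the optimal exponent, long times and fluctuations.

The relative entropy method of \cite{JW18,GLBM} is not adapted to this setting. The number of particles varies, and the birth rate is a boundary trace of the velocity, multiplied by a diverging gain $\kappa$. We rely on three ingredients instead.
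\begin{itemize}
\item Diffusion, absorption and emission combine into one self-adjoint operator on $H^1$. Its semigroup has the smoothing of the Stokes semigroup, uniformly in $\kappa$.
\item The density of vortices is controlled almost down to the interparticle distance $N^{-1/2}$.
\item Below this scale the local mass is small, so It\^o's formula for the distance between two vortices controls the singularity.
\end{itemize}
Several tools are borrowed. Mild formulations for mollified empirical measures appear in \cite{FOS20}. Nguyen and Serfaty \cite{NS26} couple heat kernel mollification with a microscopic interaction functional, for deterministic systems in $\mathbb R^d$. It\^o's formula for powers of the distance is used in \cite{FJ17}. The symmetrisation of the nonlinearity goes back to Delort and Schochet \cite{Sch95}.

The results are stated in the next two subsections. Section~\ref{sec2} contains the deterministic estimates and Section~\ref{sec3} the proofs of the main results. The particle system is constructed in Appendix~\ref{app}.

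\subsection{Main results}

\begin{assumption}\label{as1}
The field $u_0\in\mathcal C^\infty(\overline\Omega)$ is divergence free and vanishes on $\dO$.
\end{assumption}

There is no smallness condition, so taking the viscosity equal to one is only a normalisation.

\begin{assumption}\label{as2}
The initial vortices form a Poisson process of intensity $N|\omega_0(x)|\,dx$, and a vortex at $x$ has the sign of $\omega_0(x)$. Moreover $\kappa=N^\theta$ for some $\theta\in(0,1/2)$.
\end{assumption}

\begin{theorem}\label{th1}
Under Assumptions~\ref{as1} and \ref{as2}, there are constants $c$, $C$ and $(C_p)_{1\le p<2}$ such that the following holds for $N$ large, with probability at least $1-e^{-N^c}$. For all $t\le e^{N^c}$ and all $p\in[1,2)$,
\[
\|u^N_t-u_t\|_{L^p(\Omega)}\le C_p\frac{\log N}{N^\theta},\qquad
\#I_t\le CN,\qquad
\int_t^{t+1}\|\gamma^N_r\|_{L^1(\dO)}\,dr\le \frac C{N^{\theta}} .
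\]
\end{theorem}

The restriction $p<2$ is necessary, since the velocity of a point vortex is not square integrable. The exponent $\theta$ can be arbitrarily close to $1/2$. The next theorem shows that $1/2$ cannot be exceeded, and describes what happens at that scale.

Let $f=\partial_n\omega+\omega$ on $\dO$, and let $\bar\mu$ be the weak solution of
\begin{equation}\label{mubar}
\partial_t\bar\mu+u\cdot\nabla\bar\mu=\Delta\bar\mu,\qquad \partial_n\bar\mu+\bar\mu=|f|\ \text{ on }\dO,\qquad\bar\mu_0=|\omega_0| .
\end{equation}
For $t\ge0$ and $\varphi\in\mathcal C_c^\infty(\Omega)$, let $Z=-\nabla^\perp\psi^{t,\varphi}$, with $\psi^{t,\varphi}=0$ on $\dO$, solve the adjoint linearised equation on $[0,t]$:
\begin{equation}\label{adj}
-\partial_rZ-u\cdot\nabla Z+(\nabla u)^TZ+\nabla\pi=\Delta Z,\qquad Z|_\dO=0,\qquad Z_t=-\nabla^\perp\varphi .
\end{equation}

\begin{theorem}\label{th2}
Let Assumptions~\ref{as1} and \ref{as2} hold.
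\begin{enumerate}
\item For every $T$, the emitted flux $-\kappa\gamma^N$ converges in probability to $f$ in $L^1([0,T]\times\dO)$. For every $t$, $\mu^N_t$ converges vaguely in $\Omega$ to $\bar\mu_t$, in probability.
\item Suppose $\theta\ge 0.48$. There are deterministic numbers $m_N(t,\varphi)=O(N^{-\theta}\log N)$ such that the finite-dimensional distributions of
\[
(t,\varphi)\longmapsto\sqrt N\,\big(\la\omega^N_t-\omega_t,\varphi\ra-m_N(t,\varphi)\big)
\]
converge to those of the centred Gaussian field with covariance
\begin{equation}\label{cov}
\int_\Omega|\omega_0|\,\psi_0^{t,\varphi}\psi_0^{t',\varphi'}
+2\int_0^{t\wedge t'}\!\!\int_\Omega\bar\mu_r\,\nabla\psi_r^{t,\varphi}\cdot\nabla\psi_r^{t',\varphi'}\,dr .
\end{equation}
\end{enumerate}
\end{theorem}

By duality, \eqref{cov} is the covariance of $\operatorname{curl}\mathcal U$, where
\[
\partial_t\mathcal U+u\cdot\nabla\mathcal U+\mathcal U\cdot\nabla u+\nabla\Pi=\Delta\mathcal U+\sqrt{2\bar\mu}\,\xi,\qquad\nabla\cdot\mathcal U=0,\qquad\mathcal U|_\dO=0 .
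\]
Here $\xi$ is a vector space-time white noise, and $\operatorname{curl}\mathcal U_0$ is an independent white noise of intensity $|\omega_0|$. The fluctuations therefore obey the no-slip condition. Births and deaths occur at a rate of order $N$, and yet they add no boundary noise in the limit.

\begin{remark}
The numbers $m_N$ are the bias due to the finite emission rate, and they are given explicitly in \eqref{cltid}. The threshold $0.48$ has not been optimised. We do not control times beyond $e^{N^c}$, we do not track the dependence of the constants on $u_0$, and we do not treat Chorin's time-discrete algorithm.
\end{remark}

\subsection{Strong propagation of chaos}

For $i\in I_0$, let $\tau_i$ be the absorption time of vortex $i$. Let $\bar X^i$ be the reflected diffusion with drift $u$, driven by $W^i$ and started at $X^i_0$. Given $\#I_0$, the $\bar X^i$ are independent and identically distributed.

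\begin{corollary}\label{cor}
Under Assumptions~\ref{as1} and \ref{as2}, for all $T,\varepsilon>0$ there is $C$ such that
\[
\mathbb E\Big[\frac1N\sum_{i\in I_0}\ \sup_{t\le T\wedge\tau_i}|X^i_t-\bar X^i_t|\Big]\le CN^{-\theta+\varepsilon}.
\]
\end{corollary}

\section{Preliminary work}\label{sec2}

Constants implicit in $\ls$ never depend on $N$ or $\kappa$. They do not depend on time either, except in Sections~\ref{sec:clt} and \ref{sec:cor}. The constant $c>0$ may decrease from line to line. Norms are taken on $\Omega$ unless stated otherwise, and $d(x)$ is the distance to the wall.

\subsection{First results on the PDE and on the particle system}

The classical energy estimates for $u$ and $\partial_tu$, together with the regularity of the Stokes problem \cite[Ch.~III]{Tem}, give $u\in\mathcal C([0,\infty);H^2)$ and
\begin{equation}\label{ureg}
\sup_{t\ge0}e^{ct}\|u_t\|_{H^2}+\int_0^\infty\|u_t\|_{H^3}^2\,dt<\infty .
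\end{equation}
For a harmonic function $h$, differentiating $\la\omega_t,h\ra=0$ gives $\int_\dO h\,\partial_n\omega=\int(\nabla\omega-\omega u)\cdot\nabla h$. With the trace theorem, this yields
\begin{equation}\label{freg}
\sup_{t\ge0}\|f_t\|_{H^{-1/2}(\dO)}+\int_0^\infty\|f_t\|^2_{H^{1/2}(\dO)}\,dt<\infty .
\end{equation}
We write $K(x,y)=K_0(x-y)+K_1(x,y)$, where $K_0(z)=z^\perp/(2\pi|z|^2)$. A conformal map onto the disc and the maximum principle give, for $a,b\in\{0,1\}$,
\begin{equation}\label{Kb}
|\nabla_x^a\nabla_y^bK(x,y)|\ls|x-y|^{-1-a-b},\qquad |K_1(x,y)|\ls\min\big(|x-y|^{-1},d(x)^{-1}\big).
\end{equation}

\begin{theorem}\label{wp}
From any finite family of distinct points, the particle system is defined for all times. Almost surely, no two vortices meet, and there are finitely many births and deaths in each bounded time interval.
\end{theorem}

The proof is in Appendix~\ref{app}.

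\subsection{Mollification by the heat kernel}

Let $V=H^1(\Omega)$, with the scalar product $(\varphi,\chi)_V=\int\nabla\varphi\cdot\nabla\chi+\int_\dO\varphi\chi$. The associated operator is $L=-\Delta$ with the Robin condition $\partial_n\varphi+\varphi=0$. Set $V_s=D(L^{s/2})$. Then $V_s=H^s$ for $0\le s<3/2$, while $V_2$ and $V_3$ consist of the functions in $H^2$ and $H^3$ that satisfy the Robin condition.

The semigroup $Q_t=e^{-tL}$ has a symmetric kernel $q_t\ge0$. The Gaussian estimates for parabolic boundary problems \cite{EI70} and the spectral gap give
\begin{equation}\label{gauss}
q_t(x,y)+\sqrt t\,|\nabla_y q_t(x,y)|\ls\Gamma_t(x-y),\qquad\Gamma_t(z):=t^{-1}e^{-ct-c|z|^2/t}.
\end{equation}
We also have the standard bounds $|\partial_tq_t|\ls t^{-2}$ and, for $t\le1$ and $|x-y|\le c\sqrt t$, $q_t(x,y)\gtrsim1/t$.

For $\delta=\rho^2\le1$, define
\[
K_\delta(x,\cdot)=Q_\delta K(x,\cdot),\qquad k_\rho(z)=|z|^{-1}e^{-c|z|/\rho},\qquad h_\rho(z)=\rho\,(|z|+\rho)^{-2}.
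\]

\begin{lemma}\label{moll}
For $g\in W^{1,3}$, we have $|g-Q_\delta g|\ls k_\rho*|\nabla g|+\rho\|g\|_{L^\infty}$. Moreover $|K_\delta(x,y)|\ls(|x-y|+\rho)^{-1}$, and $|K-K_\delta|(x,y)\ls h_\rho(x-y)$ when $|x-y|\ge\rho$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{gauss} and the identity $(g-Q_\delta g)(y)=\int_0^\delta(q_t(y,\cdot),g)_V\,dt$. In particular $1-Q_\delta1\ls\rho$. The second bound follows from \eqref{Kb} and \eqref{gauss}. For the third, write
\[
(K-K_\delta)(x,y)=(1-Q_\delta1(y))K(x,y)+\int\big(K(x,y)-K(x,z)\big)q_\delta(y,z)\,dz .
\]
Use the bound on $\nabla_yK$ where $|z-y|\le c|x-y|$, and the Gaussian tail elsewhere.
\end{proof}

\subsection{Higher order estimates, uniformly in the emission rate}

Let $\Hh\varphi$ be the harmonic extension of $\varphi|_\dO$, so that $\int_\dO(Bm)\varphi=\la m,\Hh\varphi\ra$ for a measure $m$ on $\Omega$. For harmonic functions, the norms of $H^s(\Omega)$ and $H^{s-1/2}(\dO)$ are equivalent for $s\ge0$ \cite{LM72}.

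The key observation is that $\Hh$ is the orthogonal projection of $V$ onto $(H^1_0)^\perp$. Hence the operator
\[
\A=L+\kappa\Hh,\qquad D(\A)=V_3,\qquad(\A\varphi,\varphi)_V=\|L\varphi\|_{L^2}^2+\kappa\|\Hh\varphi\|_V^2,
\]
is self-adjoint on $V$, and $\A\ge L\ge c$. We set $S_\tau=e^{-\tau\A}$. By elliptic regularity, $S_\tau\varphi\in\mathcal C^\infty(\overline\Omega)$ for $\tau>0$.

We need a tangential derivative adapted to $\A$. Map $\Omega$ conformally onto the disc. Let $J$ be the conformal factor, so that $\Delta=J^{-1}\Delta_{\rm disc}$. Let $\Theta$ be the angular derivative and $c_1=\Theta\log J$. Then
\[
\Theta\Hh=\Hh\Theta,\qquad\Delta\Theta=\Theta\Delta+c_1\Delta,\qquad\partial_n\Theta=\Theta\partial_n+\tfrac12c_1\partial_n .
\]
Let $Eb$ be the harmonic function with $(\partial_n+1)Eb=b$ on $\dO$. Define $\mathsf k\varphi=E(\frac12c_1\varphi|_\dO)$ and $Y=\Theta+\mathsf k$. Then $Y$ maps $V_3$ into $V_2$, and
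\begin{equation}\label{comm}
\A Y\varphi=\Theta\A\varphi+c_1L\varphi+\kappa\,\mathsf k\varphi,\qquad
\Hh Y\varphi=\Theta\Hh\varphi+\mathsf k\varphi,\qquad
\|\mathsf k\varphi\|_V\ls\|\Hh\varphi\|_{L^2}.
\end{equation}
Since $\Theta$ does not vanish on $\dO$, a harmonic function $h$ satisfies
\begin{equation}\label{tang}
\|h\|_{H^{s+1}}\ls\|\Theta h\|_{H^s}+\|h\|_{H^s},\qquad s=0,1 .
\end{equation}

\begin{lemma}\label{semi}
Uniformly in $\kappa\ge2$, we have $\|\varphi\|_{H^3}+\kappa\|\Hh\varphi\|_V\ls\|\A\varphi\|_V$ for $\varphi\in V_3$. For $\varphi\in V$,
\begin{gather}
\|S_\tau\varphi\|_V+\tau\|S_\tau\varphi\|_{H^3}+\kappa\tau\|\Hh S_\tau\varphi\|_V\ls e^{-c\tau}\|\varphi\|_V,\label{S1}\\
\int_0^\infty\|S_\tau\varphi\|_V^2\,d\tau\le\tfrac12\|\varphi\|^2_{L^2},\qquad\|S_\tau\varphi\|_V\ls\tau^{-1/2}e^{-c\tau}\|\varphi\|_{L^2}.\label{S2}
\end{gather}
\end{lemma}

\begin{proof}
For $\varphi\in V_2$ we have $\la L\varphi,\Hh\varphi\ra=\|\Hh\varphi\|_V^2\ge0$. Hence
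\[
\|L\varphi\|_{L^2}^2+\kappa^2\|\Hh\varphi\|_{L^2}^2\le\|\A\varphi\|_{L^2}^2 .
\]
Apply this to $\varphi$ and to $Y\varphi$. By \eqref{comm}, $\kappa\|\Theta\Hh\varphi\|_{L^2}\ls\|\A\varphi\|_V$, and \eqref{tang} gives $\kappa\|\Hh\varphi\|_V\ls\|\A\varphi\|_V$. The same bound follows for $\|L\varphi\|_V$, and thus for $\|\varphi\|_{H^3}$.

The spectral theorem now gives \eqref{S1}. It also gives \eqref{S2}, because $(\A^{-1}\varphi,\varphi)_V\le(L^{-1}\varphi,\varphi)_V=\|\varphi\|_{L^2}^2$.
\end{proof}

We shall measure errors by the two quantities
\[
\mathcal E_0(m)=\|Q_\delta m\|_{V'},\qquad\mathcal E_1(m)=\|BQ_\delta m\|_{L^2(\dO)} .
\]
The first controls the velocity, since $\|Kg\|_{L^2}\le\|g\|_{V'}$, and the second controls the slip. Both have the form $\mathcal E_j(m)=\sup\{\la m,T_j\varphi\ra:\|\varphi\|_{\mathcal H_j}\le1\}$, with
\[
\mathcal H_0=V,\quad T_0=Q_\delta,\qquad\qquad\mathcal H_1=L^2(\dO),\quad T_1=Q_\delta\Hh .
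\]
Set $a_0(\tau)=e^{-c\tau}$ and $a_1(\tau)=e^{-c\tau}(\tau+\delta)^{-1/4}(1+\kappa\tau)^{-1/4}$.

\begin{lemma}\label{test}
Assume $\kappa\delta\le1$. For $j\in\{0,1\}$ and $s\in[0,1]$,
\begin{equation}\label{T1}
\|S_\tau T_j\varphi\|_{H^{1+2s}}\ls a_j(\tau)(\tau+\delta)^{-s}\|\varphi\|_{\mathcal H_j}.
\end{equation}
If $(\varphi_k)$ is an orthonormal basis of $\mathcal H_j$, then
\begin{equation}\label{T2}
\sum_k\int_0^\infty\big(\|S_\tau T_j\varphi_k\|_{H^1}^2+\delta^2\|S_\tau T_j\varphi_k\|_{H^3}^2\big)\,d\tau\ls\log(1/\delta).
\end{equation}
\end{lemma}

\begin{proof}
By interpolation, it suffices to prove \eqref{T1} for $s=0$ and $s=1$. Take $\|\varphi\|_{\mathcal H_j}=1$. For $\tau\le\delta$, we use Lemma~\ref{semi} and the bound
\[
\|T_j\varphi\|_V+\delta\|\A T_j\varphi\|_V\ls\delta^{-j/4}.
\]
For $j=1$ this bound comes from $\|\Hh\varphi\|_{V_{1/2}}\ls1$.

For $\tau\ge\delta$, \eqref{S1} reduces the claim to $s=0$, and it settles $j=0$. Let $j=1$ and $\chi\in V$. Interpolating between $H^{1/2}(\dO)$ and $H^{5/2}(\dO)$ in \eqref{S1},
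\[
(S_\tau\Hh\varphi,\chi)_V=\int_\dO\varphi\,(\partial_n+1)\Hh S_\tau\chi\ls\|S_\tau\chi\|_{H^1(\dO)}\ls e^{-c\tau}\tau^{-1/4}(1+\kappa\tau)^{-3/4}\|\chi\|_V .
\]
Moreover $\|(Q_\delta-1)\Hh\varphi\|_{L^2}\ls\delta^{1/4}$, so \eqref{S2} gives
\[
\|S_\tau(Q_\delta-1)\Hh\varphi\|_V\ls e^{-c\tau}\tau^{-1/2}\delta^{1/4}.
\]
Since $\delta/\tau\le2/(1+\kappa\tau)$, this proves \eqref{T1}.

For \eqref{T2}, let $g\in L^2$. By \eqref{S2} and the identity $\int_0^\infty\|\A S_\tau\chi\|_V^2\,d\tau=\frac12(\A\chi,\chi)_V$,
\[
\int_0^\infty\big(\|S_\tau Q_\delta g\|_{H^1}^2+\delta^2\|S_\tau Q_\delta g\|_{H^3}^2\big)\,d\tau\ls\|Q_{\delta/2}g\|_{L^2}^2 .
\]
It remains to bound two Hilbert--Schmidt norms. For $j=0$, the squared norm is $\int_\delta^\infty\operatorname{Tr}Q_t\,dt\ls\log(1/\delta)$. For $j=1$, the kernel of $Q_{\delta/2}\Hh$ is $O((|y-\sigma|+\rho)^{-1})$ by Lemma~\ref{moll}, which gives the same bound.
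\end{proof}

\subsection{The error due to the finite emission rate}

Define $\zeta_t$ by
\[
\la\zeta_t,\chi\ra=-\int_0^t\!\int_\dO f_r\,S_{t-r}\chi\,dr .
\]

\begin{lemma}\label{zeta}
We have $\|\zeta_t\|_{V'}\ls\kappa^{-1}\log\kappa$ and $\|\zeta_t\|_{L^2}\ls\kappa^{-1/2}$. The map $t\mapsto B\zeta_t$ is continuous in $H^{1/2}(\dO)$, and
\[
\int_0^\infty\beta_t^2\,dt\ls1,\qquad\text{where }\beta_t:=\kappa\|B\zeta_t\|_{H^{1/2}(\dO)} .
\]
Finally, $\kappa B\zeta\to-f$ in $L^2([0,T]\times\dO)$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{freg}, $|\la\zeta_t,\chi\ra|\ls\int_0^\infty\|\Hh S_\tau\chi\|_V\,d\tau$. By Lemma~\ref{semi}, the integrand is at most of order
\[
e^{-c\tau}(1+\kappa\tau)^{-1}\min\big(\|\chi\|_V,\ \tau^{-1/2}\|\chi\|_{L^2}\big).
\]
This gives the first two bounds.

Let $g=-Ef$, which is harmonic and belongs to $L^2(\mathbb R_+;H^2)$. Let $z$ solve $\partial_tz+\A z=g$ with $z_0=0$. Then $\la\zeta,\chi\ra=(z,\chi)_V$, and so $B\zeta=(\partial_n+1)\Hh z$. Since $g$ is harmonic, the energy identity reads
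\begin{equation}\label{en}
\tfrac12\tfrac d{dt}\|z\|_V^2+\|Lz\|_{L^2}^2+\kappa\|\Hh z\|_V^2=(g,\Hh z)_V .
\end{equation}
Combined with maximal regularity for self-adjoint operators, it yields
\[
\int_0^\infty\big(\kappa\|Lz\|_{L^2}^2+\kappa^2\|\Hh z\|_V^2+\|\partial_tz\|_V^2+\|\A z\|_V^2\big)\,dt\ls1 .
\]

The function $z'=Yz$ lies in $L^2(V_2)\cap H^1(L^2)\subset\mathcal C(V)$. By \eqref{comm},
\[
\partial_tz'+\A z'=g'+c_1Lz,\qquad g'=\Theta g+\mathsf k\partial_tz+\kappa\,\mathsf kz .
\]
Here $g'$ is harmonic and bounded in $L^2(\mathbb R_+;V)$. Testing with $Lz'$, as in \eqref{en}, we get
\[
\kappa\int_0^\infty\|\Hh z'\|_V^2\ls\kappa^{-1}\int_0^\infty\|g'\|_V^2+\int_0^\infty\|Lz\|_{L^2}^2\ls\kappa^{-1}.
\]
By \eqref{comm} and \eqref{tang}, $\Hh z$ is continuous in $H^2$ and $\kappa\Hh z$ is bounded in $L^2(\mathbb R_+;H^2)$. This gives the continuity of $B\zeta$ and the bound on $\beta$.

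Finally, $z\to0$ in $L^2(V_2)$, so $\kappa\Hh z=g-\partial_tz-Lz$ converges weakly to $g$ in $L^2(V)$. By \eqref{en}, $\|\kappa\Hh z\|_{L^2(V)}^2\le(g,\kappa\Hh z)_{L^2(V)}$, so the convergence is strong. Thus $\kappa B\zeta\to-f$ in $L^2(H^{-1/2})$. We conclude by interpolation with the bound on $\beta$.
\end{proof}

\section{Proofs of the main results}\label{Section_Proof}\label{sec3}

We drop the superscript $N$ from $\mu^N$ and $\gamma^N$, and we set $e=\omega^N-\omega$. Fix $0<\eta\le\min(\theta,\frac12-\theta)/100$ and put
\[
\Lambda=N^\eta,\qquad\rho=\Lambda N^{-1/2},\qquad\delta=\rho^2,\qquad\vartheta_t=1+(t+\delta)^{-1/4}.
\]
Then $\kappa\ge\Lambda^{100}$, $\kappa\rho\le\Lambda^{-99}$ and $N\delta=\Lambda^2$. Throughout, $N$ is large.

\subsection{Time evolution of the error}

Let $\chi_r$ be a smooth function of space and time that satisfies the Robin condition. Set
\[
\mathcal N_r(\chi)=\frac1N\sum_i\mathsf s_i\,b^i_r\cdot\nabla\chi(X^i_r),\qquad
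\Xi(dr,d\sigma)=\frac1N\sum_i\delta_{X^i_r}(d\sigma)\,d\ell^i_r .
\]
In It\^o's formula, the Robin condition makes the reflection term cancel the compensator of the deaths. The compensator of the births is $-\kappa\int_\dO\gamma\chi=-\kappa\la\omega^N,\Hh\chi\ra$, since at almost every time no vortex lies on the wall. We subtract the weak form of \eqref{vort}, in which $\la\omega,\Hh\chi\ra=0$, and obtain
\begin{equation}\label{itoe}
\la e_t,\chi_t\ra=\int_0^t\Big(\la e,\partial_r\chi-\A\chi\ra+\mathcal N(\chi)-\la\omega,u\cdot\nabla\chi\ra-\int_\dO f\chi\Big)dr+M_t .
\end{equation}
In the same way,
\begin{equation}\label{itomu}
\la\mu_t,\chi_t\ra=\la|\omega_0|,\chi_0\ra+\int_0^t\Big(\la\mu,\partial_r\chi+\Delta\chi\ra+\frac1N\sum_ib^i\cdot\nabla\chi(X^i)+\kappa\int_\dO|\gamma|\chi\Big)dr+\widetilde M_t .
\end{equation}
We include the initial fluctuation in the local martingales $M$ and $\widetilde M$, by revealing the initial vortices at uniform times in $[-1,0]$. Their jumps are at most $\|\chi\|_{L^\infty}/N$. Both have the predictable bracket given by
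\begin{equation}\label{bracket}
N\la M\ra_t=\int|\omega_0||\chi_0|^2+2\int_0^t\la\mu,|\nabla\chi|^2\ra\,dr+\int_0^t\!\int_\dO|\chi|^2\big(\kappa|\gamma|\,d\sigma\,dr+d\Xi\big).
\end{equation}
These formulas also hold for Hilbert-valued $\chi$.

\subsection{Concentration and the stopping time}

The following inequality is proved by the method of Pinelis \cite{Pin94}.

\begin{lemma}\label{conc}
Let $M$ be a Hilbert-valued local martingale started at $0$, with continuous bracket and jumps at most $1/\lambda$. With probability at least $1-2e^{-\Lambda}$, we have $\|M_t\|\le2\lambda\la M\ra_t+\Lambda/\lambda$ for all $t$.
\end{lemma}

\begin{proof}
The function $F=\cosh(\lambda\|\cdot\|)$ satisfies $D^2F\le\lambda^2F$, and $F(x+h)\le3F(x)$ when $\lambda\|h\|\le1$. Hence $F(M)e^{-2\lambda^2\la M\ra}$ is a supermartingale. Apply the maximal inequality.
\end{proof}

Let $\gamma^\delta=BQ_\delta\omega^N$. Let $T_*$ be the minimum of $\mathcal T=e^{\Lambda/2}$ and of the first time at which one of the following inequalities fails:
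\begin{equation}\label{boot}
\|Q_\delta\mu_t\|_{L^\infty}<\Lambda,\qquad\mathcal E_0(e_t)<\Lambda/\kappa,\qquad\|\gamma^\delta_t-B\zeta_t\|_{L^2(\dO)}<\vartheta_t/\kappa .
\end{equation}
We shall apply Lemma~\ref{conc} to at most $N^C\mathcal T$ martingales, indexed by deterministic grids. Let $\mathcal G$ be the event on which all the resulting inequalities hold and $\#I_0\le CN$. Then
\[
\mathbb P(\mathcal G)\ge1-e^{-\Lambda/4}.
\]
We work on $\mathcal G$, and we show that the three bounds in \eqref{boot} improve on $[0,T_*]$.

We first list some consequences of \eqref{boot} at times $r<T_*$. Put
\[
v=KQ_\delta\omega^N,\qquad w=v-u,\qquad Y^i=\frac1N\sum_{j\ne i}\frac{\mathbf 1_{|X^i-X^j|\le\rho}}{|X^i-X^j|}.
\]
The lower bound on $q_\delta$ gives, for all $x$,
\begin{equation}\label{mass}
\mu_r(B(x,\rho))\ls m:=\Lambda\delta .
\end{equation}
Summing over balls of radius $\rho$, we get $h_\rho*\mu\ls\rho\Lambda\log N$, and $\|k_\rho*\mu\|_{L^p}\ls\rho\Lambda$ for $p<2$. Lemma~\ref{moll} and $\int_\dO P(y,\sigma)\,d\sigma\le1$ then give
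\begin{gather}
|b^i|\ls Y^i+\Lambda,\qquad|b^i-v(X^i)|\ls Y^i+\rho\Lambda\log N,\label{c1}\\
\|u^N-v\|_{L^p}\ls\rho\Lambda\log N\quad(p<2),\qquad\int_{B(x,\rho)\cap\dO}|\gamma-\gamma^\delta|\ls\delta\Lambda\log N,\label{c2}\\
\la\mu,|g-Q_\delta g|\ra\ls\rho\Lambda\|g\|_{W^{1,3}}.\label{c3}
\end{gather}
In particular,
\begin{equation}\label{c4}
\kappa\|\gamma_r\|_{L^1(\dO)}\ls\vartheta_r+\beta_r .
\end{equation}
Next, $\|(Q_\delta-1)\omega\|_{V'}\ls\delta$ and $\|Q_\delta\omega^N\|_{L^\infty}\le\Lambda$. By elliptic regularity and interpolation,
\begin{equation}\label{c5}
\|w\|_{L^2}\ls\mathcal E_0(e)+\delta\ls\Lambda/\kappa,\qquad\|w\|_{W^{1,4}}\ls\Lambda,\qquad\|w\|_{L^\infty}\ls\Lambda\kappa^{-1/3}.
\end{equation}
Finally, \eqref{mass} and the Sobolev inequality on balls of radius $\rho$ give
\begin{equation}\label{c6}
\la\mu,|g|^2\ra\ls\Lambda\big(\|g\|_{L^2}^2+\delta^2\|g\|_{H^2}^2\big).
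\end{equation}

We shall also use the following form of Gr\"onwall's lemma. Suppose that $y$ is bounded and that
\begin{equation}\label{gron}
y(t)\le A+C\int_0^t(t-r)^{-1/2}e^{-c(t-r)}e^{-cr}y(r)\,dr .
\end{equation}
Then $y\ls A$. Indeed, H\"older's inequality gives $y(t)^3\ls A^3+\int_0^te^{-3cr}y(r)^3\,dr$.

\subsection{Interactions below the mollification scale}

A \emph{cylinder} is a set $\mathcal C=[k\delta,(k+1)\delta]\times B(x,\rho)$, where $k\in\mathbb N$ and $x$ lies in a fixed $\rho/2$-net of $\overline\Omega$. Let $\mathcal Y=N^{-1}\sum_iY^i_r\,\delta_{X^i_r}\,dr$. We restrict the measures $\mathcal Y$ and $\Xi$ to times $r\le T_*$.

\begin{lemma}\label{cyl}
On $\mathcal G$, every cylinder satisfies $\mathcal Y(\mathcal C)\ls m^2\rho$ and $\Xi(\mathcal C)\ls m\rho$.
\end{lemma}

\begin{proof}
Fix $k$, and let $\mathcal Y^*$ be the maximum of $\mathcal Y(\mathcal C)$ over $x$. It is finite by Theorem~\ref{wp}. All time integrals below run over $[k\delta,(k+1)\delta]\cap[0,T_*]$, and the martingales are stopped at $T_*$. By \eqref{mass} and \eqref{c1},
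\begin{equation}\label{locdrift}
\int\frac1N\sum_i\mathbf 1_{X^i\in B(x,4\rho)}|b^i|\,dr\ls\mathcal Y^*+m\rho .
\end{equation}

\emph{Local time.} Let $\Xi_x$ be the mass that $\Xi$ gives to $B(x,3\rho)$ during this interval. We may assume that this ball meets the wall. Take a cutoff $\phi_1\ge0$ at scale $\rho$, equal to $1$ on $B(x,3\rho)$ and supported in $B(x,4\rho)$. The function $\phi_1d$ is $O(\rho)$, its gradient is $O(1)$, and its Laplacian is $O(1/\rho)$. On the wall it vanishes, and its normal derivative is $-\phi_1$.

Apply It\^o's formula to $\la\mu,\phi_1d\ra$. Its martingale part is continuous, with bracket $O(m\delta/N)$. By Lemma~\ref{conc} with $\lambda=\Lambda/(m\rho)$, this part is $O(m\rho)$. Using \eqref{mass} and \eqref{locdrift} for the other terms, we get
\begin{equation}\label{lt}
\Xi_x\ls m\rho+\mathcal Y^* .
\end{equation}

\emph{Close pairs.} Take a cutoff $\phi_2\ge0$, equal to $1$ on $B(x,2\rho)$ and supported in $B(x,3\rho)$. Define
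\[
F=\frac1{N^2}\sum_{i\ne j}g(X^i,X^j),\qquad g(y,z)=\phi_2(y)\phi_2(z)|y-z| .
\]
We have $0\le g\ls\rho$ and $|\nabla g|\ls1$. On the support of $g$, we also have $\Delta_yg\ge\phi_2(y)\phi_2(z)|y-z|^{-1}-C/\rho$. Since vortices do not meet, It\^o's formula applies to $F$. Its terms are bounded as follows.
\begin{itemize}
\item The values of $F$ at the endpoints are $O(m^2\rho)$.
\item The Laplacians contribute at least $\mathcal Y(\mathcal C)-Cm^2\rho$.
\item The drift contributes $O(m(\mathcal Y^*+m\rho))$, by \eqref{locdrift}.
\item The reflection and the compensator of the deaths contribute $O(m\Xi_x)$.
\item Births increase $F$, so they have the favourable sign.
\item The martingale made of the Brownian part and the compensated deaths has jumps $O(m\rho/N)$ and bracket $O(m^2\delta(m+\Xi_x)/N)$. By Lemma~\ref{conc} with $\lambda=\Lambda/(m^2\rho)$, it is $O(m^2\rho+m\Xi_x)$.
\end{itemize}
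Together with \eqref{lt}, this gives $\mathcal Y^*\ls m^2\rho+m\mathcal Y^*$. Since $m\to0$, the last term can be absorbed. Then \eqref{lt} gives the bound on $\Xi$.
\end{proof}

In other words, at the resolution of cylinders, $\mathcal Y$ has density $O(\Lambda^2\rho)$ in the bulk and $\Xi$ has density $O(\Lambda)$ on the wall. The weights used below are $a_j(t-r)$, powers of $t-r+\delta$, and $\Gamma_{t-r+\delta}$. On a cylinder they vary by a bounded factor, up to a change of $c$. We can therefore integrate them against $\mu$, $\mathcal Y$, $\Xi$ and $|\gamma-\gamma^\delta|$ as if these measures had the stated densities.

In particular, let $R_r=N^{-1}\sum_i|b^i_r-v_r(X^i_r)|$. By \eqref{c1},
\begin{equation}\label{R}
\int_{k\delta}^{(k+1)\delta}R_r\mathbf 1_{r<T_*}\,dr\ls\delta\rho\Lambda^2\log N .
\end{equation}

\subsection{Bounding the density}

From now on, for $t\le T_*$, we denote by $t'$ the first multiple of $N^{-5}$ strictly larger than $t$. Lemma~\ref{conc} is uniform in the running time, so we only need test functions indexed by $t'$.

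\begin{lemma}\label{dens}
On $\mathcal G$, for $t\le T_*$, we have $\|Q_\delta\mu_t\|_{L^\infty}\ls\Lambda^{1/2}$ and $\mu_t(\overline\Omega)\ls1$.
\end{lemma}

\begin{proof}
Use \eqref{itomu} with $\chi_r=q_{t'-r+\delta}(x,\cdot)$, where $x$ lies in an $N^{-5}$-net. Write $\tau=t-r$. The initial term is $O(1)$.

\emph{Drift.} Split $b^i=u(X^i)+w(X^i)+(b^i-v(X^i))$. By \eqref{c5}, \eqref{c1} and Lemma~\ref{cyl}, the last two pieces contribute at most
\[
C\big(\Lambda^2\kappa^{-1/3}+\Lambda^2\rho\log N\big)\int_0^\infty\tau^{-1/2}e^{-c\tau}\,d\tau\ls1 .
\]

\emph{Births.} Split $\gamma=(\gamma-\gamma^\delta)+(\gamma^\delta-B\zeta)+B\zeta$. By \eqref{c2}, the first piece contributes $O(\kappa\rho\Lambda\log N)$. Since $\|\Gamma_\tau(x-\cdot)\|_{L^2(\dO)}\ls\tau^{-3/4}e^{-c\tau}$, the second contributes at most $C\int_0^t\tau^{-3/4}e^{-c\tau}\vartheta_r\,dr\ls1$. The birth term is therefore $O(1+\mathfrak b_t(x))$, where
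\[
\mathfrak b_t(x)=\int_0^t\!\int_\dO\Gamma_{\tau+\delta}(x-\sigma)\,\kappa|B\zeta_r(\sigma)|\,d\sigma\,dr .
\]
By Lemma~\ref{zeta}, $\int_\Omega\mathfrak b_t\ls1$. The embedding $H^{1/2}(\dO)\subset L^{1/\eta}(\dO)$ also gives
\[
\mathfrak b_t(x)\ls\int_0^t(\tau+\delta)^{-1/2-\eta/2}e^{-c\tau}\beta_r\,dr\ls\delta^{-\eta/2}\le\Lambda^{1/2}.
\]

\emph{Martingale.} We have $\chi\ls1/\delta$, so the jumps are $O(\Lambda^{-2})$. By \eqref{bracket}, \eqref{mass} and Lemma~\ref{cyl},
\[
\la\widetilde M\ra_t\ls\frac{\Lambda+\mathfrak b_t(x)}{N\delta}.
\]
Lemma~\ref{conc} with $\lambda=\Lambda$ gives $|\widetilde M_t|\ls1+\mathfrak b_t(x)$.

The total mass is $O(\Lambda)$, and the first derivatives of $q$ are $O(N^2)$ at times larger than $\delta$. We can thus pass from the grid to all $t\le T_*$ and all $x$. Using \eqref{ureg} for the drift term that contains $u$,
\[
Q_\delta\mu_t(x)\ls1+\mathfrak b_t(x)+\int_0^te^{-cr}(\tau+\delta)^{-1/2}\la\mu_r,\Gamma_{\tau+\delta}(x-\cdot)\ra\,dr .
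\]
Taking the supremum in $x$ gives \eqref{gron} for $\|Q_\delta\mu_t\|_{L^\infty}$, with $A\ls\Lambda^{1/2}$. Integrating in $x$, and using $Q_\delta1\ge1/2$, gives \eqref{gron} for $\mu_t(\overline\Omega)$, with $A\ls1$.
\end{proof}

\subsection{Bounding the error terms}

\begin{lemma}\label{nl}
For $r<T_*$ and $\chi\in W^{2,3}$,
\[
|\mathcal N_r(\chi)-\la\omega_r,u_r\cdot\nabla\chi\ra|\ls e^{-cr}(\mathcal E_0(e_r)+\delta)\|\chi\|_{H^2}+\big(R_r+\rho\Lambda^2+\Lambda^2\kappa^{-6/5}\big)\|\chi\|_{W^{2,3}} .
\]
\end{lemma}

\begin{proof}
Replacing $b^i$ by $v(X^i)$ costs $R_r\|\nabla\chi\|_{L^\infty}$. By \eqref{c3}, replacing $\la\omega^N,v\cdot\nabla\chi\ra$ by $\la Q_\delta\omega^N,v\cdot\nabla\chi\ra$ costs $O(\rho\Lambda^2\|\chi\|_{W^{2,3}})$.

Any divergence-free field $a\in W^{1,4}$ tangent to the wall satisfies
\[
\int(\operatorname{curl}a)\,a\cdot\nabla\chi=-\int a\otimes a:\nabla\nabla^\perp\chi-\frac12\int_\dO|a|^2\,\nabla^\perp\chi\cdot n .
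\]
Apply this to $v=u+w$ and to $u$. Since $u=0$ on the wall, the difference is at most of order
\[
\|u\|_{L^\infty}\|w\|_{L^2}\|\chi\|_{H^2}+\big(\|w\|_{L^3}^2+\|w\|_{L^2(\dO)}^2\big)\|\chi\|_{W^{2,3}} .
\]
We have $\|w\|_{L^3}^2\ls\|w\|_{L^2}^{4/3}\|w\|_{H^1}^{2/3}$. The trace inequality in a boundary layer of small width $l$ gives
\[
\|w\|^2_{L^2(\dO)}\ls l^{-1}\|w\|_{L^2}^2+l^{3/2}\|\nabla w\|_{L^4}^2 .
\]
Take $l=\kappa^{-4/5}$ and use \eqref{c5}.
\end{proof}

\begin{lemma}\label{vel}
On $\mathcal G$, for $t\le T_*$,
\[
\mathcal E_0(e_t)\ls\kappa^{-1}\log\kappa,\qquad\|\gamma^\delta_t-B\zeta_t\|_{L^2(\dO)}\ls\frac{\vartheta_t}{\Lambda\kappa}.
\]
\end{lemma}

\begin{proof}
Fix $j\in\{0,1\}$. For $\|\varphi\|_{\mathcal H_j}\le1$, use \eqref{itoe} with $\chi_r=S_{t'-r}T_j\varphi$:
\begin{equation}\label{mild}
\la e_t-\zeta_t,\chi_t\ra=\int_0^t\big(\mathcal N_r(\chi_r)-\la\omega_r,u_r\cdot\nabla\chi_r\ra\big)\,dr+M_t(\varphi).
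\end{equation}
We have $\|\chi_t-T_j\varphi\|_V\ls N^{-5}\delta^{-5/4}$ and $\|\chi_t-T_j\varphi\|_{H^3}\ls\delta^{-5/4}$. Hence $\|\chi_t-T_j\varphi\|_{L^\infty}\ls N^{-5/4}$. The supremum over $\varphi$ of the left-hand side of \eqref{mild} is therefore $\mathcal E_j(e_t-\zeta_t)+O(N^{-1})$.

\emph{Martingale.} We regard $M$ as a single $\mathcal H_j$-valued martingale, whose bracket is the sum of \eqref{bracket} over an orthonormal basis. By \eqref{c6} and \eqref{T2}, the Brownian part of $N\la M\ra_t$ is $O(\Lambda\log N)$.

By \eqref{T1} with $s=\eta$, the operator $S_\tau T_j:\mathcal H_j\to L^\infty$ has norm $O(\Lambda a_j(\tau))$. By \eqref{c4} and Lemma~\ref{cyl}, the other parts of $N\la M\ra_t$ are at most of order
\[
\Lambda^2a_j(t)^2+\Lambda^2\int_0^ta_j(t-r)^2(\vartheta_r+\beta_r+\Lambda)\,dr\ls\Lambda^3(1+a_j(t))^2 .
\]
Here we used $\|a_j^2\|_{L^2(\mathbb R_+)}\ls\sqrt{\log N}$. The jumps are $O(\Lambda N^{-3/4})$. Lemma~\ref{conc} with $\lambda=\sqrt N/(1+a_j(t'))$ gives
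\[
\|M_t\|_{\mathcal H_j}\ls\Lambda^3N^{-1/2}(1+a_j(t)).
\]

\emph{Nonlinear terms.} Since $H^{7/3}\subset W^{2,3}$, \eqref{T1} gives $\|\chi_r\|_{W^{2,3}}\ls a_j(t-r)(t-r+\delta)^{-2/3}$. This is integrable in $r$, uniformly in $\delta$. By \eqref{R}, the last term in Lemma~\ref{nl} contributes at most $C(\rho\Lambda^2\log N+\Lambda^2\kappa^{-6/5})\ls(\Lambda\kappa)^{-1}$.

Collecting these bounds,
\begin{equation}\label{final}
\mathcal E_j(e_t-\zeta_t)\ls\frac{1+a_j(t)}{\Lambda\kappa}+\int_0^t\frac{a_j(t-r)}{(t-r+\delta)^{1/2}}\,e^{-cr}\big(\mathcal E_0(e_r)+\delta\big)\,dr .
\end{equation}
For $j=0$, Lemma~\ref{zeta} turns \eqref{final} into \eqref{gron} with $A\ls\kappa^{-1}\log\kappa$. This proves the first claim.

For $j=1$, we have $\int_0^\infty a_1(\tau)\tau^{-1/2}\,d\tau\ls\kappa^{-1/4}\log\kappa$. Hence $\mathcal E_1(e_t-\zeta_t)\ls\vartheta_t/(\Lambda\kappa)$. Since $B\omega=0$,
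\[
\gamma^\delta-B\zeta=BQ_\delta(e-\zeta)+B(Q_\delta-1)(\zeta+\omega).
\]
The operator $\Hh$ maps $L^2(\dO)$ into $V_{1/2}$. The last term therefore has norm at most of order
\[
\delta^{1/4}\|\zeta\|_{L^2}+\delta^{3/4}\|\omega\|_V\ls(\kappa\rho)^{1/2}\kappa^{-1}\le(\Lambda\kappa)^{-1}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

The three quantities in \eqref{boot} are right-continuous in time. If $T_*<\mathcal T$, one of the inequalities must therefore fail at time $T_*$. On $\mathcal G$, and for $N$ large, this contradicts Lemmas~\ref{dens} and \ref{vel}. Hence $T_*=\mathcal T$ on $\mathcal G$.

For $t<\mathcal T$, \eqref{c2}, \eqref{c5} and Lemma~\ref{vel} give
\[
\|u^N_t-u_t\|_{L^p}\ls\rho\Lambda\log N+\kappa^{-1}\log\kappa\ls N^{-\theta}\log N .
\]
The number of vortices is bounded by Lemma~\ref{dens}. The bound on the slip follows from \eqref{c4} and Lemma~\ref{zeta}. This proves the theorem with $c=\eta/2$.\qed

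We record two further consequences, valid on $\mathcal G$. By \eqref{c3} and \eqref{c5}, $\la\mu,|w|\ra\ls\Lambda^2/\kappa$. Together with \eqref{R}, this gives the first of the bounds
\begin{equation}\label{drifterr}
\int_t^{t+1}\frac1N\sum_i|b^i_r-u_r(X^i_r)|\,dr\ls\frac{\Lambda^2}\kappa,\qquad\|e_t\|_{(W^{1,3})'}\ls\frac\Lambda\kappa .
\end{equation}
The second follows from \eqref{c3} and \eqref{boot}.

\subsection{Proof of Theorem~\ref{th2}}\label{sec:clt}

Fix $t\le T$ and $\varphi\in\mathcal C_c^\infty(\Omega)$. We work on $\mathcal G$, whose probability tends to one, and we stop all martingales at $T_*$.

\paragraph{The dual equation.}
Define
\[
\B_r\chi(y)=u_r(y)\cdot\nabla\chi(y)+\int K(x,y)\cdot\nabla\chi(x)\,\omega_r(x)\,dx .
\]
By \eqref{ureg} and elliptic regularity, $\|\B_r\chi\|_V\ls\|\chi\|_{H^2}$ and $\|\B_r\chi\|_{H^{5/4}}\ls\|\chi\|_{H^{2.9}}$. Expanding $\omega^N=\omega+e$,
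\[
\mathcal N(\chi)-\la\omega,u\cdot\nabla\chi\ra=\la e,\B\chi\ra+\mathcal Q(\chi),\qquad\mathcal Q(\chi)=\iint_{x\ne y}K(x,y)\cdot\nabla\chi(x)\,e(dx)\,e(dy).
\]
Let $\chi\in\mathcal C([0,t];H^2)$ solve the Volterra equation
\begin{equation}\label{volt}
\chi_r=S_{t-r}\varphi+\int_r^tS_{r'-r}\B_{r'}\chi_{r'}\,dr' .
\end{equation}
Since $\Hh\varphi=0$, the norm $\|\A\varphi\|_V$ does not depend on $\kappa$. Lemma~\ref{semi} and Gr\"onwall's lemma first bound $\chi$ in $H^2$. Inserting this bound in \eqref{volt}, we get
\begin{equation}\label{chib}
\|\chi_r\|_{H^{2.9}}\ls1,\qquad\|\Hh\chi_r\|_V\ls\kappa^{-1}\log\kappa .
\end{equation}
By interpolation, $\|\chi_r\|_{L^\infty(\dO)}\ls\kappa^{-1/2}$.

Apply \eqref{itoe} to the smooth function $S_h\chi_r$, and let $h\to0$ with $N$ fixed. Then $S_h\chi_r\to\chi_r$ in $\mathcal C^1$, because $S_h\chi_r$ is bounded in $H^{2.9}$. Also $S_h\B\chi\to\B\chi$ in $H^{5/4}\subset\mathcal C^0$, because $\Hh$ is bounded on $V_{5/4}=H^{5/4}$. We obtain
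\begin{equation}\label{cltid}
\la e_t,\varphi\ra=m_N(t,\varphi)+M_t+\int_0^t\mathcal Q_r(\chi_r)\,dr,\qquad m_N(t,\varphi):=-\int_0^t\!\int_\dO f\chi .
\end{equation}
By \eqref{freg} and \eqref{chib}, $m_N=O(\kappa^{-1}\log\kappa)$.

As $\kappa\to\infty$, the forms of the operators $\A$ increase to the form $\|\Delta\chi\|_{L^2}^2$ on $V_2\cap H^1_0=H^2_0$. This is the form of the no-slip Stokes operator, written for stream functions. By the monotone convergence theorem for forms \cite{Sim78}, $S_\tau$ converges strongly in $V$, for each $\tau>0$, to the Stokes semigroup composed with $1-\Hh$. By \eqref{S1}, the convergence also holds in $H^2$.

Dominated convergence and Gr\"onwall's lemma now allow us to pass to the limit in \eqref{volt}. The limit equation is the mild form of \eqref{adj}. Thus, by \eqref{chib},
\begin{equation}\label{chiconv}
\chi_r\to\psi^{t,\varphi}_r\quad\text{in }\mathcal C^1(\overline\Omega),\quad\text{for each }r .
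\end{equation}

\paragraph{The flux and the density.}
By \eqref{c2} and Lemma~\ref{vel}, $\kappa(\gamma-B\zeta)\to0$ in $L^1([0,T]\times\dO)$. Lemma~\ref{zeta} then gives $-\kappa\gamma\to f$.

Let $\tilde\chi$ solve \eqref{volt} with $Q$ in place of $S$ and $u\cdot\nabla$ in place of $\B$. It is also bounded in $H^{2.9}$. The same regularisation, applied to \eqref{itomu}, gives
\[
\la\mu_t,\varphi\ra=\la|\omega_0|,\tilde\chi_0\ra+\kappa\int_0^t\!\int_\dO|\gamma|\tilde\chi+\int_0^t\frac1N\sum_i\big(b^i-u(X^i)\big)\cdot\nabla\tilde\chi(X^i)\,dr+\widetilde M_t .
\]
The third term vanishes in the limit by \eqref{drifterr}, and $\la\widetilde M\ra_t\ls\Lambda/N$. The first two terms converge to $\la|\omega_0|,\tilde\chi_0\ra+\int_0^t\int_\dO|f|\tilde\chi$, which equals $\la\bar\mu_t,\varphi\ra$ by \eqref{mubar}. This proves the first part of the theorem. Since the mass is bounded, the convergence extends to continuous test functions that vanish on the wall.

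\paragraph{The quadratic term.}
Assume $\theta\ge0.48$, so that $\eta\le0.0002$. Let $l=N^{-0.27}$. With a smooth radial cutoff in $x-y$, split $K$ into a near part, supported in $|x-y|\le2l$, and a far part $K^l$, supported in $|x-y|\ge l$.

The derivatives of $K^l$ of order at most one in each variable are $O((|x-y|+l)^{-3})$. By \eqref{drifterr}, we can write $e=g_0+\nabla\cdot g$ with $g_0$ and $g$ of size $O(\Lambda/\kappa)$ in $L^{3/2}$. Young's inequality gives $\|K^le\|_{W^{1,3}}\ls l^{-5/3}\Lambda/\kappa$. The far part of $\mathcal Q(\chi)$ is therefore
\[
\la e,\nabla\chi\cdot K^le\ra=O\big(l^{-5/3}\Lambda^2\kappa^{-2}\big)=o(N^{-1/2}).
\]

We symmetrise the near part in $x$ and $y$. The kernel $K_0$ is odd, and $\nabla\chi$ is $0.9$-H\"older by \eqref{chib}. Using \eqref{Kb} for $K_1$, the symmetrised kernel is bounded by
\[
C\,\frac{\mathbf 1_{|x-y|\le2l}}{|x-y|}\,\Big(\frac l{d(x)+l}\Big)^{0.9}.
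\]
The last factor varies by a bounded ratio over distances of order $l$, and its integral over $\Omega$ is $O(l^{0.9})$. We bound $|e|$ by $\mu+|\omega|$. We use \eqref{mass} for pairs of vortices at distance larger than $\rho$, and Lemma~\ref{cyl} for closer pairs. The time integral of the near part is then at most of order
\[
l^{1.9}\int_0^T\big(\Lambda+\|\omega_r\|_{L^\infty}\big)^2\,dr\ls\Lambda^2N^{-0.513}=o(N^{-1/2}),
\]
where we used \eqref{ureg}.

\paragraph{The martingale.}
The jumps of $\sqrt NM$ are $O(N^{-1/2})$. In \eqref{bracket}, the boundary term is $O(\Lambda/\kappa)$, by \eqref{c4}, Lemma~\ref{cyl} and the bound $\|\chi\|^2_{L^\infty(\dO)}\ls1/\kappa$. The function $|\nabla\psi^{t,\varphi}_r|^2$ is continuous and vanishes on the wall. By \eqref{chiconv} and the first part of the theorem, the other two terms converge in probability to those of \eqref{cov}.

The same argument applies to the cross brackets of finitely many pairs $(t,\varphi)$, and at all intermediate times. The martingale central limit theorem \cite[Ch.~VIII]{JS03} and \eqref{cltid} conclude the proof.\qed

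\subsection{Proof of Corollary~\ref{cor}}\label{sec:cor}

Let $\bar\ell^i$ be the local time of $\bar X^i$, and set
\[
D_i=\int_0^{T\wedge\tau_i}|b^i_r-u_r(X^i_r)|\,dr .
\]
For $x\in\dO$ and $y\in\overline\Omega$, we have $n(x)\cdot(y-x)\le C|x-y|^2$. The process $X^i-\bar X^i$ has finite variation, and $u\in L^1([0,T];W^{1,\infty})$. Gr\"onwall's lemma therefore gives
\[
\sup_{t\le T\wedge\tau_i}|X^i_t-\bar X^i_t|\ls D_i\exp\big(C(\ell^i+\bar\ell^i)_{T\wedge\tau_i}\big).
\]

Apply It\^o's formula to a smooth function equal to $d$ near the wall. This shows that $(\ell^i+\bar\ell^i)_{T\wedge\tau_i}\ls1+D_i+M_i^*$, where $M_i^*$ is the maximal function of a continuous martingale with bounded bracket. Since $\Omega$ is bounded, we may assume $D_i\le1$. The distance is then $O(D_ie^{CM_i^*})$.

We have $e^{CM_i^*}\le N^{\varepsilon/2}$, except on an event of probability $O(e^{-c\log^2N})$. On $\mathcal G$, \eqref{drifterr} gives $N^{-1}\sum_iD_i\ls N^{2\eta-\theta}$. The exceptional events contribute a negligible amount. It remains to choose $\eta\le\varepsilon/4$.\qed

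\appendix
\section{Proof of Theorem~\ref{wp}}\label{app}

We first consider \eqref{SDE} for a fixed number $M$ of vortices, without births or deaths, and show that they do not meet. The argument adapts the one for the whole plane \cite{Tak85}.

Let $\phi$ be a smooth function that vanishes near $0$ and equals $1$ on $[1,\infty)$. Define
\[
K^\epsilon(x,y)=-\nabla_x^\perp\big[\phi(|x-y|/\epsilon)\,G(x,y)\big].
\]
This kernel is smooth, divergence free and tangent to the wall. It satisfies $|K^\epsilon|\ls(1+|\log|x-y||)/|x-y|$. The reflected system with kernel $K^\epsilon$ is well posed \cite{Sai87}, and it preserves the uniform law on $\Omega^M$. It coincides with \eqref{SDE} until two vortices come within distance $\epsilon$.

Start this system from the uniform law. Apply It\^o's formula on $[0,1]$ to $F(X^1-X^2)$, where $F(z)=\frac12\log(|z|^2+\epsilon^2)$. By stationarity, the expected total variation of each term is an explicit integral.
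\begin{itemize}
\item The Laplacian contributes $O(1)$, since $\|\Delta F\|_{L^1(\mathbb R^2)}=2\pi$.
\item The drift due to a third vortex contributes $O(1)$, since $|\nabla F(z)|\le1/|z|$.
\item The reflection contributes $O(1)$, since the Revuz measure of the local time is a multiple of the surface measure.
\item For the mutual drift, $K_0$ and the perpendicular gradient of the cutoff are orthogonal to $x-y$. By \eqref{Kb}, $|K^\epsilon(x,y)\cdot\nabla F(x-y)|\ls d(x)^{-1/2}|x-y|^{-3/2}$, which is integrable.
\end{itemize}
The martingale has expected bracket $O(|\log\epsilon|)$. Hence $\mathbb E\sup_{t\le1}|F(X^1_t-X^2_t)|\ls|\log\epsilon|^{1/2}$. The probability that the pair comes within distance $\epsilon$ is thus $O(|\log\epsilon|^{-1/2})$. The same holds on any bounded time interval, so there is no collision from almost every starting point.

Now start from arbitrary distinct points of $\overline\Omega$. The first collision time $\tau$ is positive. By Girsanov's theorem for the regularised systems, the law at time $t>0$, restricted to $\{t<\tau\}$, is absolutely continuous. The Markov property gives $\mathbb P(t<\tau<\infty)=0$. Letting $t\to0$, we get $\tau=\infty$ almost surely.

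Finally, we run this motion until the first birth or death, update the configuration, and repeat. A new vortex has an absolutely continuous position on the wall, so it is almost surely distinct from the others. The total birth rate is $\kappa N\|\gamma^N_t\|_{L^1(\dO)}\le\kappa\,\#I_t$. The number of births is therefore dominated by a Yule process, and each vortex dies at most once. Hence the construction does not explode.\qed

\end{document}
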